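\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\ol}{\overline}
\newcommand{\KK}{\mathbf K}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
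\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Finiteness and vanishing of Chow groups of local rings\\
modulo numerical equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Grothendieck group of every Noetherian local ring, taken
modulo numerical equivalence, is a free abelian group of finite rank.
This removes all hypotheses from a theorem of Kurano.
The rank is bounded by the sum of the even local $\ell$-adic Betti numbers,
and this bound is attained.

We also prove that, on an equidimensional local ring of dimension $d>0$ which
is a quotient of a regular local ring, all cycles of dimension less than $d/2$
are numerically trivial. If the ring contains a field, so are the cycles of
dimension $d/2$, and this range is optimal. Kurano had obtained this for cones
over smooth complex projective varieties, assuming the standard conjectures.
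As a consequence, four-dimensional Gorenstein rings containing a field are
numerically Roberts.
\end{abstract}

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring. A bounded complex $F$ of finite free
modules with homology of finite length can be paired with a finitely generated
module $M$ by
\[
\chi_F(M)=\sum_i(-1)^i\length H_i(F\otimes_RM).
\]
Kurano \cite{Ku} used this pairing to define numerical equivalence on
Grothendieck groups and Chow groups of $R$. We write $\ol{K_0^\m(R)}$,
$\ol{G_0(R)}$ and $\ol{A_*(R)_\Q}$ for the quotients (see Section~\ref{s2}).

His main theorem \cite[Theorem 3.1]{Ku} says that these groups have finite
rank if $R$ is an excellent quotient of a regular local ring which either
contains $\Q$ or is essentially of finite type over a field, $\Z$ or a complete
discrete valuation ring. He expected the same for all local rings
\cite[Section 4]{Ku}. His proof uses a regular alteration of $\Spec R$.
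Such alterations are not known to exist for general complete local rings of
positive residue characteristic, and as far as we know the finiteness has
remained open for these rings. Our main theorem settles the question.

\medskip\noindent
{\bf Theorem \ref{main}}
\newcommand{\mainstatement}{%
Let $(R,\m)$ be any Noetherian local ring. Then $\ol{G_0(R)}$ and
$\ol{K_0^\m(R)}$ are free abelian groups of the same finite rank $r(R)$.

More precisely, let $\ell$ be an odd prime invertible in $R$. Let $(O,\n)$ be an
excellent strictly henselian local ring, flat over $R$, with $\m O=\n$
(for example, the completion of the strict henselization of $R$). Then
\[
r(R)\le\sum_{i}\dim_{\Ql}H^{2i}_{\n}(\Spec O,\Ql)<\infty .
\]}
{\it\mainstatement}

\medskip
If $R$ is a quotient of a regular local ring, then $r(R)$ is also the dimension
of $\ol{A_*(R)_\Q}$. In Section~\ref{s4} we show that the bound is attained, and
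that $r(A_P)$ is bounded as $P$ runs over the primes of an excellent ring $A$.

The next question is which of the groups $\ol{A_i(R)_\Q}$ can be non-zero.
Let $R$ be equidimensional of dimension $d$. For $d\ge2$ the group
$\ol{A_1(R)_\Q}$ vanishes, by work of Foxby \cite{Fo} and Roberts \cite{Ro}.
The example of Dutta, Hochster and McLaughlin \cite{DHM} has $d=3$ and
$\ol{A_2(R)_\Q}\ne0$. For the cone over a smooth complex projective variety,
Kurano \cite[Section 7]{Ku} proved that $\ol{A_i(R)_\Q}=0$ for $i\le d/2$,
provided that homological and numerical equivalence agree on the variety.
His proof builds on Roberts and Srinivas \cite{RS}. We prove the vanishing
without this conjecture and for arbitrary singularities.

\medskip\noindent
{\bf Theorem \ref{van}}
\newcommand{\vanstatement}{%
Let $(R,\m)$ be a Noetherian local ring of positive dimension, and let $d_0$ be
the least dimension of an irreducible component of $\Spec\widehat R$.
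Let $M$ be a finitely generated $R$-module. Assume that
\begin{itemize}
\item[(1)] $\dim M<d_0/2$, or
\item[(2)] $R$ contains a field and $\dim M\le d_0/2$.
\end{itemize}
Then $\chi_F(M)=0$ for every $F\in C^\m(R)$.}
{\it\vanstatement}

\medskip
Here $C^\m(R)$ is the category of complexes $F$ as above. The range in (2) is
optimal in every dimension (Example~\ref{sharp}). One case is left open: we do
not know whether the theorem holds for $\dim M=d_0/2$ when $R$ contains no field
and $d_0\ge4$ is even (Remark~\ref{gap}).

Section~\ref{s6} contains two applications. Theorem~\ref{serre} gives the
vanishing of the intersection multiplicity $\chi(M,N)$ when only $M$ has finite
projective dimension and $\dim N$ is small. Theorem~\ref{gor} answers, for rings
containing a field, the question raised in \cite[Section 6]{Ku} whether
four-dimensional Gorenstein rings are numerically Roberts.

Bounding a numerical group by a finite-dimensional cohomology theory is a
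classical idea \cite[Example 19.1.4]{Fu}; Tabuada \cite{Ta} applied it to smooth
proper dg categories. Buchweitz and van Straten \cite{BS} used the topological
$K$-theory of the link of a complex hypersurface singularity to study Hochster's
theta pairing. We use $K(1)$-local algebraic $K$-theory, which Thomason's descent
theorem and Gabber's finiteness theorem control without any alteration of
$\Spec R$.

The equal characteristic part of Theorem~\ref{van} rests on a known
factorization through the intersection complex. It is closely related to the
lifting of cycles to intersection homology in \cite{BBFGK} and \cite{We}.
In mixed characteristic the decomposition theorem is not available. We combine
it on the generic fibre with a weight estimate on the special fibre.

\section{Numerical equivalence}\label{s2}

Let $(R,\m)$ be a Noetherian local ring. Write $K_0^\m(R)$ for the Grothendieck
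group of $C^\m(R)$ modulo quasi-isomorphisms, and $G_0(R)$ for that of finitely
generated modules. Then $\chi$ is a pairing $K_0^\m(R)\times G_0(R)\to\Z$.

\begin{Definition}
The groups $\ol{K_0^\m(R)}$ and $\ol{G_0(R)}$ are the quotients by the left and
right kernels of $\chi$. We let $r(R)$ be the supremum of the integers $r$ for
which there are $F_1,\dots,F_r\in C^\m(R)$ and finitely generated modules
$M_1,\dots,M_r$ with $\det(\chi_{F_a}(M_b))\ne0$.
\end{Definition}

\begin{Lemma}\label{rank}
\begin{itemize}
\item[(1)] If $r(R)$ is finite, then $\ol{K_0^\m(R)}$ and $\ol{G_0(R)}$ are free
abelian groups of rank $r(R)$.
\item[(2)] Let $(R,\m)\to(R',\m')$ be a flat homomorphism of Noetherian local
rings with $\m R'=\m'$. Then $\chi_{F\otimes R'}(M\otimes R')=\chi_F(M)$.
In particular $r(R)\le r(R')$.
\end{itemize}
\end{Lemma}

\begin{proof}
(1) Choose $F_a$ and $M_b$ giving a non-singular matrix of size $r=r(R)$.
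Adding one more complex $F$ and one more module gives a singular matrix.
Hence each $\chi_F$ is a rational linear combination of the $\chi_{F_a}$.
So $(\chi_{F_1},\dots,\chi_{F_r})$ embeds $\ol{G_0(R)}$ in $\Z^r$, with image of
rank $r$. The argument for $\ol{K_0^\m(R)}$ is symmetric.

(2) The functor $-\otimes_RR'$ is exact and preserves length.
\end{proof}

\begin{Remark}\label{chow}
Suppose that $R$ is a quotient of a regular local ring. Kurano defines
$\ol{A_i(R)_\Q}$ as the quotient of the rational Chow group $A_i(R)_\Q$ by the
classes killed by the localized Chern characters of all $F\in C^\m(R)$.
He shows \cite[Sections 2 and 3]{Ku} that the Riemann--Roch map induces an
isomorphism
\[
\ol\tau:\ol{G_0(R)}\otimes\Q\longrightarrow
\ol{A_*(R)_\Q}=\bigoplus_i\ol{A_i(R)_\Q}.
\]
He also shows that $\ol{A_i(R)_\Q}=0$ for all $i\le s$ if and only if
$\chi_F(M)=0$ for all $F$ and all $M$ with $\dim M\le s$. This translates
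Theorems~\ref{main} and~\ref{van} into statements on Chow groups. For such a
ring, $d_0$ is the least dimension of a component of $\Spec R$.
\end{Remark}

\section{Proof of the main theorem}\label{s3}

\begin{Theorem}\label{main}
\mainstatement
\end{Theorem}

We use three theorems of Gabber. All schemes in them are Noetherian, with $\ell$
invertible.
\begin{itemize}
\item[(G1)] If $f$ is a morphism of finite type between quasi-excellent schemes,
then $Rf_*$ preserves bounded constructible complexes of $\Z/\ell^n$-modules
\cite[XIII, 1.1.1]{ILO}.
\item[(G2)] An open subset of a strictly local scheme of dimension $a>0$ has
$\ell$-cohomological dimension at most $2a-1$ \cite[XVIII$_{\rm A}$, 1.1]{ILO}.
\item[(G3)] If $\iota$ is a closed immersion of codimension $c$ between regular
schemes, then $\iota^!\Z/\ell^n\cong\Z/\ell^n(-c)[-2c]$ \cite[XVI, 3.1.1]{ILO}.
\end{itemize}

Fix an excellent strictly henselian local ring $(O,\n)$ with residue field
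$\kappa$, and an odd prime $\ell$ invertible in $O$. A \emph{pair} $(T,W)$
consists of a separated $O$-scheme $T$ of finite type and a closed subset $W$.
A morphism $(T',W')\to(T,W)$ is an $O$-morphism $g:T'\to T$ with
$g^{-1}(W)\subset W'$. By (G1), the groups $H^q_W(T,\Z/\ell^n)$ are finite and
vanish for $q$ large, independently of $n$. Hence $H^*_W(T,\Ql)$ is
finite-dimensional.

Let $K(T\text{ on }W)$ be the $K$-theory spectrum of perfect complexes on $T$
that are acyclic off $W$. In its non-connective form it is the fibre of
$K(T)\to K(T\setminus W)$ \cite[Theorem 7.4]{TT}. Write $\KK=L_{K(1)}K$ for the
$K(1)$-localization at $\ell$, and put
\[
\Phi(T,W)=\pi_0\KK(T\text{ on }W)[1/\ell].
\]
The localization map gives a homomorphism
$\rho:K_0(T\text{ on }W)\to\Phi(T,W)$ which commutes with pull-back.
The following lemma is a standard consequence of Thomason's work \cite{Th};
compare \cite{BCM}.

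\begin{Lemma}\label{phi}
The group $\pi_0\KK(T\text{\rm\ on }W)$ is a finitely generated
$\Z_\ell$-module. There is an isomorphism
\[
\Phi(T,W)\cong\bigoplus_iH^{2i}_W(T,\Ql)
\]
which is natural in the pair $(T,W)$.
\end{Lemma}

\begin{proof}
The scheme $T$ has finite Krull dimension. By (G2) and passage to the limit, the
residue fields of $\Spec O$ have bounded $\ell$-cohomological dimension.
So do those of $T$, which are finitely generated over them with bounded
transcendence degree. Under these two conditions, Thomason's descent theorem in
the form \cite[Theorem 7.14]{CM} says that $\KK/\ell^n$ is an \'etale sheaf of
spectra on $T$ which is the limit of its Postnikov tower.

By the theorems of Gabber \cite{Ga} and Suslin \cite{Su}, for every strictly
henselian local ring $O'$ in which $\ell$ is invertible, $\KK(O')$ is equivalent
to $\ell$-adic topological $K$-theory $KU_\ell$. Moreover
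$\pi_{2i}(\KK(O')/\ell^n)=\mu_{\ell^n}(O')^{\otimes i}$, naturally in $O'$.
Hence the map from the constant sheaf with value $\KK(O)/\ell^n$ to $\KK/\ell^n$
is an equivalence on stalks. Fix an equivalence $\KK(O)\simeq KU_\ell$.
Since $K(1)$-local spectra are $\ell$-complete, we obtain
\[
\KK(T\text{ on }W)\simeq\varprojlim_nR\Gamma_W(T_{\text{\'et}},KU_\ell/\ell^n),
\]
naturally in $(T,W)$. Here the constant sheaves are Postnikov completed.

For each $n$ there is an Atiyah--Hirzebruch spectral sequence. It consists of
finite groups and has a bounded number of columns, so we may take the limit over
$n$. This gives a natural spectral sequence
\[
H^q_W(T,\Z_\ell)\otimes_{\Z_\ell}\pi_mKU_\ell\ \Longrightarrow\
\pi_{m-q}\KK(T\text{ on }W),
\]
which proves the first assertion. The Adams operation $\psi^2$ of $KU_\ell$ acts
on the spectral sequence, and it acts on the row $m=2i$ by $2^i$. Therefore the
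spectral sequence degenerates after inverting $\ell$. The operator $\psi^2$ on
$\Phi(T,W)$ is diagonalizable, and its $2^i$-eigenspace is naturally
$H^{2i}_W(T,\Ql)$.
\end{proof}

The Euler characteristic is induced by a map of spectra, so it extends to $\Phi$.

\begin{Lemma}\label{lambda}
Let $T$ be proper over $O$ with closed fibre $W$, and let $\mathcal G$ be a
coherent sheaf on $T$. There is a $\Ql$-linear map
$\lambda_{\mathcal G}:\Phi(T,W)\to\Ql$ such that
\[
\lambda_{\mathcal G}(\rho(F))=
\sum_q(-1)^q\length_OH^q(T,F\otimes^L\mathcal G)
\]
for every perfect complex $F$ on $T$ that is acyclic off $W$.
\end{Lemma}

\begin{proof}
The exact functor $F\mapsto R\Gamma(T,F\otimes^L\mathcal G)$ takes values in the
category of bounded complexes of $O$-modules with cohomology of finite length.
By d\'evissage, the connective $K$-theory of this category is $K(\kappa)$.
We get a map from the connective cover of $K(T\text{ on }W)$ to $K(\kappa)$.
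On $\pi_0$ it is the Euler characteristic, with values in $K_0(\kappa)=\Z$.

Spectra that are bounded above are $K(1)$-acyclic, so passing to the connective
cover does not change $\KK$. Localizing, we get a homomorphism
\[
\pi_0\KK(T\text{ on }W)\longrightarrow\pi_0\KK(\kappa)=\Z_\ell .
\]
It is $\Z_\ell$-linear, as is any additive map between finitely generated
$\Z_\ell$-modules. The map $K_0(\kappa)\to\pi_0\KK(\kappa)$ is a ring
homomorphism, so it is the inclusion $\Z\subset\Z_\ell$. Inverting $\ell$ gives
$\lambda_{\mathcal G}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Phi=\Phi(\Spec O,\{\n\})$. Suppose that $F_1,\dots,F_r\in C^\n(O)$ and
finitely generated $O$-modules $M_1,\dots,M_r$ satisfy
$\det(\chi_{F_a}(M_b))\neq0$. By Lemma~\ref{lambda} we have
$\chi_{F_a}(M_b)=\lambda_{M_b}(\rho(F_a))$. Hence $\rho(F_1),\dots,\rho(F_r)$ are
linearly independent over $\Ql$. Thus $r(R)\le r(O)\le\dim\Phi$ by
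Lemma~\ref{rank}\,(2). The theorem follows from Lemma~\ref{phi} and
Lemma~\ref{rank}\,(1).
\end{proof}

\section{The rank of $\ol{G_0(R)}$}\label{s4}

We first show that the bound in Theorem~\ref{main} is attained.

\begin{Example}
Let $X$ be a smooth projective variety over an algebraically closed field, with
hyperplane class $h$. Assume that the cycle map
${\rm CH}^*(X)\otimes\Ql\to H^*(X,\Ql)$ is bijective. Grassmannians and products
of projective spaces have this property. Let $R$ be the local ring at the vertex
of the cone over $X$, and let $O$ be its henselization.

Rational and numerical equivalence agree on ${\rm CH}^*(X)_\Q$. By
\cite[Section 7]{Ku}, $r(R)$ is therefore the dimension of the cokernel of $h$ on
${\rm CH}^*(X)_\Q$. Since $X$ has no odd cohomology, the Gysin sequence of the
punctured cone identifies $H^{2i}_\n(\Spec O,\Ql)$ with the kernel of $h$ on
$H^{2i-2}(X,\Ql)$. The kernel and cokernel of $h$ on $H^*(X,\Ql)$ have the same
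dimension, so equality holds in Theorem~\ref{main}.
\end{Example}

The bound also makes the finiteness uniform.

\begin{Theorem}\label{uniform}
If $A$ is an excellent ring, then $\sup\{r(A_P)\mid P\in\Spec A\}$ is finite.
\end{Theorem}

\begin{proof}
Covering $\Spec A$ by $\Spec A[1/3]$ and $\Spec A[1/5]$, we may assume that an
odd prime $\ell$ is invertible in $A$. Let $b(P)$ be the total dimension of
$H^*_P(\Spec A_P^{\rm sh},\Z/\ell)$. The strict henselization $A_P^{\rm sh}$ is
excellent, so $r(A_P)\le b(P)$ by Theorem~\ref{main} and universal coefficients.

Let $\iota:W\to\Spec A$ be an integral closed subscheme. By (G1), the complex
$\iota^!\Z/\ell$ is bounded and constructible. Choose a dense regular open subset
$W^0\subset W$ on which its cohomology sheaves are locally constant, of total rank
$c$. For $P\in W^0$, apply (G3) to the closed point of the strict localization of
$W$ at $P$. This gives $b(P)\le c$. By Noetherian induction, $b$ is bounded.
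\end{proof}

\section{Vanishing in the lower half of the dimensions}\label{s5}

\begin{Theorem}\label{van}
\vanstatement
\end{Theorem}

\begin{Example}\label{sharp}
Let $d\ge3$. Let $R$ be the local ring at the origin of the variety of
$\lceil d/2\rceil\times(\lfloor d/2\rfloor+1)$ matrices of rank at most one, over
an algebraically closed field. It is a Cohen--Macaulay domain of dimension $d$.
By \cite[Section 7]{Ku}, $\ol{A_i(R)_\Q}\ne0$ for every $i$ with $d/2<i\le d$.
So the range in (2) cannot be enlarged. For $d\le2$ a regular ring shows the same.
\end{Example}

To prove Theorem~\ref{van}, we first reduce to a point of a scheme of finite type
with finite residue field. We then prove a vanishing in \'etale cohomology, and
transfer it to $\chi$ by the lemmas of Section~\ref{s3}.

The reduction follows the method of Peskine--Szpiro and Hochster; see
\cite[Lemma 3.1]{La} for a related statement over regular rings. We have to
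preserve both the Euler characteristic and equidimensionality. Consider the
following situation.
\begin{itemize}
\item[$(*)$] $X$ is an integral affine scheme, either (a) of finite type over
$\Fp$, or (b) flat and of finite type over $\Z_p$. The point $x\in X$ is a closed
point of characteristic $p$, and $\dim\cO_{X,x}=d>0$.
\end{itemize}

\begin{Lemma}\label{reduce}
Let $(R,\m)$ be a complete local domain of dimension $d$. Suppose that
$\chi_F(M)\ne0$ for some $F\in C^\m(R)$ and some $M$ with $\dim M\le s<d$.
Then the same holds with $R$ replaced by $\cO_{X,x}$, for some $(X,x)$ as in
$(*)$. If $R$ contains a field, we may take $X$ of type {\rm(a)}.
\end{Lemma}

\begin{proof}
We may assume that $\chi_F$ vanishes on all modules of dimension less than $s$,
and that $M=R/P$ for a prime $P$ with $\dim R/P=s$.

By prime avoidance, there is a system of parameters $t_1,\dots,t_d$ with
$t_1,\dots,t_{d-s}\in P$. In mixed characteristic $(0,p)$ we can arrange that
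$t_1=p$ if $p\in P$, and that $t_d=p$ if $p\notin P$. By Cohen's structure
theorem, $R$ is finite over a complete regular local subring $A$ which has the
same residue field and has $t_1,\dots,t_d$ as a regular system of parameters.
For any ring containing the $t_a$, a bar denotes its quotient by
$(t_1,\dots,t_{d-s})$. Thus $M$ is a finite $\ol A$-module.

Let $A_0\subset A$ be the subring generated by the $t_a$. It is a polynomial ring
over $\Fp$ or $\Z$, and $A_0\to A$ is a regular homomorphism. By Popescu's theorem
\cite{Po}, $A$ is a filtered colimit of smooth $A_0$-algebras.

\smallskip\noindent
\emph{Descending the data.}
A power of each $t_a$ is null-homotopic on $F$. Take the entries of the
differentials of $F$, the entries of these homotopies, and generators of $R$ as
an $A$-module. Let $A'\subset A$ be a finitely generated $A_0$-algebra over which
all these elements are integral. Since $A$ is normal, we may replace $A'$ by its
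normalization. Let $R'\subset R$ be the $A'$-algebra generated by the chosen
elements. Then:
\begin{itemize}
\item $F=F'\otimes_{R'}R$ for a bounded complex $F'$ of finite free $R'$-modules,
on which a power of each $t_a$ is null-homotopic;
\item $R'\otimes_{A'}A\to R$ is surjective;
\item $\Spec R'\to\Spec A'$ is universally open, because $R'$ is a domain which is
a finite extension of the normal domain $A'$ \cite[14.4.4]{EGA}.
\end{itemize}
The module $M$ is generically free over $\ol A$. Going far enough in the colimit,
we find a smooth $A_0$-algebra $B$, a factorization $A'\to B\to A$, a finite
$R'\otimes_{A'}\ol B$-module $N$ and an element $g\in B$ with the following
properties. We have $N\otimes_BA\cong M$ over $R'\otimes_{A'}A$, the image of $g$
in $\ol A$ is non-zero, and $N_g$ is free over $\ol B_g$.

The sequence $t_1,\dots,t_d$ is regular on $B$. The ring $D=B/(t_1,\dots,t_d)$ is
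smooth over $\Z$ if $\Q\subset R$, and smooth over $\Fp$ otherwise. After
inverting an element of $B$ that is a unit in $A$, we may assume that $D$ is a
domain.

\smallskip\noindent
\emph{Constancy of the Euler characteristic.}
Let $C$ be a $B$-algebra which is a regular local ring with regular system of
parameters $t_1,\dots,t_d$. Write $\chi^C$ for the alternating sum of the
$C$-lengths of homology, and set
\begin{equation}\label{nu}
\nu(C)=\chi^C\bigl((F'\otimes_{R'}N)\otimes^L_BC\bigr)
=\sum_i(-1)^i\chi^C\bigl(F'\otimes_{R'}\Tor_i^B(N,C)\bigr).
\end{equation}
The sum is finite, since $B$ is regular of finite dimension. The homology modules
of $F'\otimes_{R'}N$ have finite filtrations whose quotients are finite
$D$-modules $L$. For such a module, $L\otimes_B^LC=L\otimes^L_DC/\m_C$. Since $D$
is a regular domain, the Euler characteristic of this complex is the rank of $L$
over $D$. Hence $\nu(C)$ does not depend on $C$.

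Take $C=A$. For $i>0$, the module $\Tor_i^B(N,A)=\Tor_i^{\ol B}(N,\ol A)$ is killed
by a power of $g$, so it has dimension less than $s$. Its support in
$\Spec(R'\otimes_{A'}A)$ lies in $\Supp M$. So it has a finite filtration whose
quotients are $R$-modules of dimension less than $s$, and it contributes zero to
\eqref{nu}. Thus $\nu(A)=\chi_F(M)\ne0$.

\smallskip\noindent
\emph{Specializing.}
Choose a maximal ideal $\mathfrak q$ of $B$ containing all $t_a$. Its residue
field is finite. Choose $y_1,\dots,y_c\in B$ lifting a regular system of
parameters of $D_{\mathfrak q}$. If $\Q\subset R$, take $y_1$ to be the residue
characteristic; this is possible because $D$ is smooth over $\Z$. The ring
$C=B_{\mathfrak q}/(y_1,\dots,y_c)$ is regular with regular system of parameters
$t_1,\dots,t_d$. It has positive characteristic if $R$ contains a field.

We have $\nu(C)\ne0$. By \eqref{nu}, the ring $R''=R'\otimes_{A'}C$ has a prime
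$P''$ containing $t_1,\dots,t_{d-s}$ such that $\chi^C(F'\otimes_{R'}R''/P'')\ne0$.
Let $Q''\subset P''$ be a minimal prime. By universal openness, $R''/Q''$ is a
finite extension of $C$. By going-down, all its maximal ideals have height $d$.
For one of the localizations $R_1$ of $R''/Q''$ at a maximal ideal we have
\[
\chi_{F'\otimes R_1}(R_1/P''R_1)\ne0,\qquad\dim R_1/P''R_1\le s .
\]
The ring $R_1$ is the local ring at a closed point $x$ of an integral affine
scheme $X$ of finite type over $\Z$. If it has positive characteristic, we are in
case (a).

Otherwise, let $p$ be the residue characteristic and base change to $\Z_p$.
This does not change the completed local ring at $x$, which is equidimensional.
So all components of $X\otimes\Z_p$ through $x$ have dimension $d$ at $x$, and
they are flat over $\Z_p$. Filter the base change of $R_1/P''R_1$ by quotients by
primes, and choose one with non-zero Euler characteristic. A component of
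$X\otimes\Z_p$ containing its support is as in case (b).
\end{proof}

Let $(X,x)$ be as in $(*)$, and let $\ell\ne p$ be an odd prime. By de Jong
\cite[Theorems 4.1 and 6.5]{dJ}, there is a projective, surjective and generically
finite morphism $\pi:Z\to X$ with $Z$ integral and regular. For a constructible
complex $\cL$ of $\Ql$-sheaves on $X$, write $H^q_x(\cL)$ for the cohomology of
$\Spec\cO_{X,x}^{\rm sh}$ with coefficients in $\cL$ and support in the closed
point.

\begin{Proposition}\label{zero}
The unit $u:\Ql\to R\pi_*\Ql$ induces the zero map on $H^q_x$ for $q<d$.
In case {\rm(a)} it does so for $q=d$ as well.
\end{Proposition}

We recall what we need from \cite{BBD} on schemes of finite type over $\Fp$.
\begin{itemize}
\item[(W1)] The functors $Rf_*$ and $f^!$ preserve the condition of having weights
$\ge0$ (5.1.14).
\item[(W2)] A complex has weights $\le w$ if and only if each perverse cohomology
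sheaf $\pH^m$ has weights $\le w+m$. Subquotients of a mixed perverse sheaf of
weights $\le w$ are mixed of weights $\le w$ (5.4.1, 5.1.7, 5.3.1).
\item[(W3)] A morphism from a complex of weights $\le-1$ to a complex of weights
$\ge0$ becomes zero over $\ol{\mathbb F}_p$ (5.1.15).
\item[(W4)] If $Y$ is reduced and equidimensional of dimension $n$, the shifted
intersection complex $\cI_Y={\rm IC}_Y[-n]$ is pure of weight $0$ (5.3.2).
\end{itemize}
For $Y$ as in (W4), the complex $\cI_Y$ lies in degrees $\ge0$, and the canonical
map $\Ql\to\mathcal H^0(\cI_Y)$ is injective. Define $\cB_Y$ by the triangle
\begin{equation}\label{BY}
\cB_Y\longrightarrow\Ql\longrightarrow\cI_Y\longrightarrow\cB_Y[1].
\end{equation}
Each cohomology sheaf of $\cB_Y[1]$ is a quotient of the corresponding cohomology
sheaf of $\cI_Y$. By (W4), $\cB_Y$ therefore has weights $\le-1$.

\begin{proof}[Proof of Proposition \ref{zero} in case {\rm(a)}]
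The costalk condition for ${\rm IC}_X$ gives $H^q_x(\cI_X)=0$ for $q\le d$. So
$H^q_x(\cB_X)\to H^q_x(\Ql)$ is surjective for $q\le d$. Since $Z$ is smooth,
$R\pi_*\Ql$ has weights $\ge0$ by (W1). By (W3), the composite
$\cB_X\to\Ql\to R\pi_*\Ql$ is zero over $\ol{\mathbb F}_p$, and hence on $H^q_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero} in case {\rm(b)}]
Let $j:X_\eta\to X$ be the generic fibre and $i:Y\to X$ the reduced special fibre.
Both are equidimensional of dimension $n=d-1$. We use the perverse $t$-structure
on $X$ obtained by gluing the usual ones on $X_\eta$ and $Y$ \cite[Section 4]{Il}:
\begin{align*}
\cL\in\pD^{\le0}&\iff j^*\cL\in\pD^{\le-1}\ \text{ and }\ i^*\cL\in\pD^{\le0},\\
\cL\in\pD^{\ge0}&\iff j^*\cL\in\pD^{\ge-1}\ \text{ and }\ i^!\cL\in\pD^{\ge0}.
\end{align*}
The nearby cycle functor is $t$-exact \cite[Section 4]{Il}, and $i^*Rj_*$ is
obtained from it by taking derived inertia invariants. So $i^*Rj_*$ is left
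$t$-exact for the usual $t$-structures on $X_\eta$ and $Y$. The triangle
$i^!\to i^*\to i^*Rj_*j^*$ then gives
\begin{equation}\label{amp}
i^*\bigl(\pD^{\ge0}(X)\bigr)\subset\pD^{\ge-1}(Y).
\end{equation}

The constant sheaf lies in $\pD^{\le d}(X)$. Truncating it gives a triangle
\[
\cB\longrightarrow\Ql\longrightarrow\cC[-d]\longrightarrow\cB[1],
\qquad\cB\in\pD^{\le d-1}(X),\quad\cC\text{ perverse}.
\]
For $q<d$ we have $H^q_x(\cC[-d])=0$, so $H^q_x(\cB)\to H^q_x(\Ql)$ is surjective.
It suffices to show that the composite $w:\cB\to\Ql\to R\pi_*\Ql$ is zero on
$H^*_x$.

\begin{Claim}\label{generic}
We have $j^*w=0$.
\end{Claim}

The scheme $Z_\eta$ is smooth over $\Q_p$ and projective over $X_\eta$. The
relative hard Lefschetz theorem \cite[6.2.10]{BBD} holds for it, since it can be
checked over an algebraic closure. By Deligne's splitting criterion \cite{De},
$j^*R\pi_*\Ql$ is the direct sum of its shifted perverse cohomology sheaves,
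already over $\Q_p$. Write it as $\mathcal P[-n]\oplus\cL'$, where
$\mathcal P$ is its $n$-th perverse cohomology sheaf.

Let $U\subset X_\eta$ be a smooth dense open subset over which $\pi$ is finite
\'etale. Then $\cL'|_U=0$. The component of $j^*u$ in $\cL'$ is thus an element of
$H^0(Z_\eta,\Ql)$ that vanishes on the dense open subset $\pi^{-1}(U)$. So it is
zero, and $j^*u$ factors through $\mathcal P[-n]$. Since
$j^*\cB\in\pD^{\le n-1}(X_\eta)$, every morphism $j^*\cB\to\mathcal P[-n]$ is zero.
This proves Claim~\ref{generic}.

\begin{Claim}\label{weights}
The complex $i^*\cB$ has weights $\le-1$, and $i^!R\pi_*\Ql$ has weights $\ge0$.
\end{Claim}

We have $i^*\cB\in\pD^{\le n}(Y)$, and $i^*\cC[-d]\in\pD^{\ge n}(Y)$ by
\eqref{amp}. Hence
\[
\pH^m(i^*\cB)\longrightarrow\pH^m(\Q_{\ell,Y})
\]
is injective for every $m$. We show that its composite with the map to
$\pH^m(\cI_Y)$ is zero. Only $m=n$ needs an argument.

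The complex $\cB$ vanishes on the smooth locus of $X_\eta$. A subsheaf of
$\Q_{\ell,X}$ with zero generic stalk is zero, so $\mathcal H^0(\cB)\to\Ql$ is the
zero map. On a dense open subset of $Y$, the functors $\pH^n$ and $\mathcal H^0[n]$
agree on the complexes in question. So $\pH^n(i^*\cB)\to{\rm IC}_Y$ vanishes on a
dense open subset. It is then zero, because ${\rm IC}_Y$ has no non-zero subobject
with nowhere dense support.

By \eqref{BY}, $\pH^m(i^*\cB)$ is therefore a subquotient of $\pH^m(\cB_Y)$ for
every $m$. The first assertion follows from (W2).

For the second, choose a closed immersion $\iota:Z\to\Pi$, of codimension $c$,
into a smooth $\Z_p$-scheme. Let $\iota_0:Z_0\to\Pi_0$ be its special fibre, and
let $i_Z:Z_0\to Z$ be the inclusion. Applying (G3) to $Z\subset\Pi$ and to
$\Pi_0\subset\Pi$ gives
\[
i_Z^!\Ql\cong\iota_0^!\Ql(c-1)[2c-2].
\]
This has weights $\ge0$ by (W1), since $\Pi_0$ is smooth. By base change,
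$i^!R\pi_*\Ql$ is its direct image on $Y$, so it also has weights $\ge0$.
This proves Claim~\ref{weights}.

By Claim~\ref{generic}, $w$ lifts to a morphism $\cB\to i_*i^!R\pi_*\Ql$. By
adjunction, $w$ factors as
\[
\cB\longrightarrow i_*i^*\cB\xrightarrow{\ i_*v\ }i_*i^!R\pi_*\Ql
\longrightarrow R\pi_*\Ql
\]
for a morphism $v$ on $Y$. By Claim~\ref{weights} and (W3), $v$ is zero over
$\ol{\mathbb F}_p$. Hence $w$ is zero on $H^*_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Suppose that $\chi_F(M)\ne0$. By Lemma~\ref{rank}\,(2) we may complete $R$.
We may then replace $M$ by a quotient $R/P$, and $R$ by its quotient by a minimal
prime contained in $P$. This is a complete local domain of dimension $d\ge d_0$.
By Lemma~\ref{reduce}, we may assume that $R=\cO_{X,x}$ as in $(*)$.

Choose a prime $P$ with $\chi_F(R/P)\neq0$ and with $s=\dim R/P$ minimal.
Then either $2s<d$, or $2s=d$ and we are in case (a).

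Let $V\subset Z\times_X\Spec R$ be the closure, with its reduced structure, of a
closed point of the fibre over $P$. Then $V\to\Spec R/P$ is proper and generically
finite, of some degree $e>0$. The class of $R\Gamma(V,\cO_V)$ in $G_0(R)$ is
$e[R/P]$ plus a combination of modules of dimension less than $s$. By the
projection formula and the minimality of $s$,
\begin{equation}\label{nonzero}
\sum_q(-1)^q\length H^q(V,F\otimes_R\cO_V)=e\,\chi_F(R/P)\ne0 .
\end{equation}

Put $O=R^{\rm sh}$. Let $T$ and $Z_O$ be the base changes of $V$ and $Z$ to $O$,
with closed fibres $W$ and $E$. We show that
\begin{equation}\label{cd}
H^q_W(T,\Ql)=0\quad\text{for }q>2s .
\end{equation}
Let $f:T\to\Spec O$ be the structure map. By the dimension inequality for
$V\to\Spec R/P$, the fibre of $f$ over a point whose closure has dimension $a$ has
dimension at most $s-a$. By proper base change, $R^mf_*\Z/\ell^k$ is therefore
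supported on a closed subset of dimension at most $s-m/2$. By (G2), its cohomology
with support in the closed point vanishes in degrees above $2s-m$. The Leray
spectral sequence gives \eqref{cd}.

Now consider the pull-back maps
\[
\Phi(\Spec O,\{\n\})\longrightarrow\Phi(Z_O,E)\longrightarrow\Phi(T,W),
\]
and decompose them by Lemma~\ref{phi}. For $i\le s$, the first map is zero on the
summand $H^{2i}$, by Proposition~\ref{zero}. For $i>s$, the summand $H^{2i}$ of
$\Phi(T,W)$ is zero, by \eqref{cd}. So the composite is zero, and
$\rho(F\otimes_R\cO_T)=0$. By flat base change and Lemma~\ref{lambda}, the left
side of \eqref{nonzero} equals $\lambda_{\cO_T}(\rho(F\otimes_R\cO_T))=0$.
This is a contradiction.
\end{proof}

\begin{Remark}\label{gap}
For $d_0=2$, statement (2) holds for all rings by Roberts' theorem \cite{Ro}. So the
only case not covered is that of a ring containing no field, with $d_0\geq4$ even
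and $\dim M=d_0/2$. To treat $q=d$ in case (b) by the method above, one would need
the largest subobject of $\cC$ supported on $Y$ to have weights $\le d-1$. This is
a statement of weight-monodromy type; compare \cite[Conjecture 4.1.1]{HZ}.
We have not proved it.
\end{Remark}

\section{Applications of Theorem \ref{van}}\label{s6}

Let $M$ and $N$ be non-zero finitely generated $R$-modules. Assume that $M$ has
finite projective dimension and that $M\otimes_RN$ has finite length. Put
\[
\chi(M,N)=\sum_i(-1)^i\length\Tor_i^R(M,N).
\]
The inequality $\dim M+\dim N<\dim R$ does not force $\chi(M,N)=0$ \cite{DHM}.
KC \cite{KC} has recently shown that it does not do so even when both modules have
finite projective dimension. A stronger inequality suffices.

\begin{Theorem}\label{serre}
Let $R$ be a Noetherian local ring whose completion is equidimensional of
dimension $d$, and let $M$ and $N$ be as above. Then $\chi(M,N)=0$ if
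\[
\dim M+2\dim N<d .
\]
If $R$ contains a field and $\dim M<d$, the same holds when $\dim M+2\dim N=d$.
\end{Theorem}

\begin{proof}
We may assume that $R$ is complete. Put $c=\dim M$. Since $M\otimes_RN$ has finite
length, the annihilator of $N$ contains a system of parameters $y_1,\dots,y_c$ for
$M$. Every component of $R'=R/(y_1,\dots,y_c)$ has dimension at least $d-c>0$.
Let $F$ be a finite free resolution of $M$. Then $F\otimes_RR'$ has homology of
finite length, and $\chi(M,N)=\chi_{F\otimes R'}(N)$. Apply Theorem~\ref{van} to
$R'$.
\end{proof}

\begin{Example}
The conclusion can fail when $\dim M+2\dim N=d+1$. Let $R_0$ be the ring of
Example~\ref{sharp} of dimension $2n-1$, where $n\ge2$. Since it is
Cohen--Macaulay, $K_0^\m(R_0)$ is generated by resolutions of modules of finite
length and finite projective dimension \cite[Proposition 2]{RS}. So there are such
a module $M_0$ and a module $N$ of dimension $n$ with $\chi(M_0,N)\ne0$.
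Put $R=R_0[[y_1,\dots,y_c]]$ and $M=M_0\otimes_{R_0}R$, and let the $y_a$ act on $N$
by zero. Then $\chi(M,N)=\chi(M_0,N)\neq0$, while
$\dim M+2\dim N=c+2n=\dim R+1$.
\end{Example}

A $d$-dimensional quotient $R$ of a regular local ring is called
\emph{numerically Roberts} if $\ol\tau([R])\in\ol{A_d(R)_\Q}$. Kurano
\cite[Section 6]{Ku} proved this property for Gorenstein rings of dimension at most
three, and for four-dimensional Gorenstein cones over smooth complex projective
varieties. It fails for the five-dimensional Gorenstein ring of Miller and Singh
\cite{MS}.

\begin{Theorem}\label{gor}
Let $(R,\m)$ be a four-dimensional Gorenstein local ring which contains a field
and is a quotient of a regular local ring. Then $R$ is numerically Roberts.
If $R$ has positive characteristic, then $e_{HK}(J)=\length(R/J)$ for every
$\m$-primary ideal $J$ of finite projective dimension, where $e_{HK}$ is the
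Hilbert--Kunz multiplicity.
\end{Theorem}

\begin{proof}
Write $\ol\tau([R])=\ol\tau_4+\dots+\ol\tau_0$ with
$\ol\tau_i\in\ol{A_i(R)_\Q}$. Since $R$ is Gorenstein, $\ol\tau_3=0$
\cite[Section 6]{Ku}. By Theorem~\ref{van}\,(2) and Remark~\ref{chow}, we have
$\ol{A_i(R)_\Q}=0$ for $i\le2$. So $R$ is numerically Roberts. By
\cite[Theorem 6.4]{Ku}, a Cohen--Macaulay ring of positive characteristic is
numerically Roberts exactly when the stated equality holds for all such $J$.
\end{proof}

\end{document}
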